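\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[english]{babel}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fk}{\ensuremath{(\mathrm{F}_\kappa)}}

\title{A fixed point theorem for higher rank groups over non-archimedean local fields and all their lattices on Hadamard manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}

\textit{Consider an almost simple algebraic group $G$ of rank at least two over an arbitrary non-archimedean local field. We prove that $G$, acting continuously, and every lattice of $G$, cocompact or not, fix a point whenever they act by isometries on a complete simply connected manifold of non-positive curvature. The manifold may have infinite dimension and infinite rank, and it need not be symmetric or have curvature bounded below. This removes the restrictions on the field, on the lattice and on the manifold from a theorem of Viola. The result also holds for groups of finite covolume on exotic affine buildings, for mildly singular CAT(0) targets, and for measurable cocycles with no integrability assumption.}

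\section{Introduction}

A simple algebraic group of higher rank over a local field has Kazhdan's Property (T), so that the group and its lattices fix a point whenever they act continuously by isometries on a Hilbert space. One may ask what remains of this when the Hilbert space is allowed to be non-positively curved. The best known infinite-dimensional examples are the symmetric spaces of finite rank attached to Pontryagin spaces. Groups of rank one have many actions on them \cite{bim}, whereas higher rank Lie groups and their cocompact lattices are rigid \cite{duc2015sup,duc2023}.

The non-archimedean case was taken up by Viola \cite{viola}. He proved that a higher rank almost simple group $G$ over a non-archimedean local field $\F$ has a fixed point for every continuous isometric action on a simply connected symmetric space of finite rank and non-positive curvature operator, provided that $\F$ has characteristic zero and a residue field with at least three elements. These two conditions are not needed when $G$ contains a quotient of $\mathrm{SL}_3(\F)$ by a finite subgroup. He obtained the same conclusion for cocompact lattices when the residue field is large in terms of the rank.

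By a \textit{Hadamard manifold} we mean a complete simply connected Riemannian manifold of non-positive sectional curvature, modelled on a real Hilbert space of any dimension, separable or not. The spaces of \cite{viola} are particular cases. Our main result is the following:

\begin{thm} \label{Main}
Let $\F$ be any non-archimedean local field, and let $G$ be the group of $\F$-points of a connected almost simple linear algebraic group with $\mathrm{rank}_\F(G)\geq 2$. Let $X$ be any Hadamard manifold.
\begin{enumerate}[label=(\alph*)]
\item Every continuous isometric action of $G$ on $X$ has a fixed point in $X$.
\item Every isometric action on $X$ of a lattice $\Gamma<G$, cocompact or not, has a fixed point in $X$.
\end{enumerate}
The same holds if $G$ is a finite product of such groups, over possibly different fields.
\end{thm}

Each remaining hypothesis is needed. A group of rank one acts properly on a tree, hence on a Hilbert space, and so do its lattices. Over $\R$ or $\mathbb{C}$ there is the action on the symmetric space. An embedding of abstract fields $\mathbb{Q}_p\to\mathbb{C}$ gives a discontinuous action of $\mathrm{SL}_3(\mathbb{Q}_p)$ on $\mathrm{SL}_3(\mathbb{C})/\mathrm{SU}(3)$ with no fixed point. Finally, the Bruhat-Tits building shows that $X$ cannot be an arbitrary CAT(0) space.

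An example of infinite rank is the manifold of positive invertible operators $A$ on a Hilbert space such that $A-1$ is Hilbert-Schmidt \cite{larotonda}. Let $\pi$ be a representation of a lattice $\Gamma<G$ by bounded operators, such that every $\pi(\gamma)\pi(\gamma)^*-1$ is Hilbert-Schmidt. By Theorem \ref{Main}, the action $A\mapsto\pi(\gamma)A\pi(\gamma)^*$ fixes some $A$, so the representation $A^{-1/2}\pi A^{1/2}$ is unitary.

Some cases of Theorem \ref{Main} besides those of \cite{viola} were known. Wang \cite{wang} treated finite-dimensional targets, allowing a fixed point at infinity, for groups acting cocompactly on complexes whose links have first eigenvalue larger than $1/2$. Under the same spectral condition, Izeki and Nayatani \cite{in} obtained a fixed point inside Hadamard manifolds of any dimension; see also \cite{gromov,pansu}. This accounts for cocompact lattices in type $\widetilde{A}_2$, and for cocompact lattices over a large residue field. Lavy \cite{lavy} proved a fixed point theorem for certain Steinberg groups on Hadamard manifolds with curvature bounded below, which applies to the non-cocompact lattices $\mathrm{SL}_n(\F_p[t])$ with $n\geq 3$ and $p\geq 5$. For Hilbert space targets, Oppenheim \cite{oppenheim} established Property (T) for unimodular groups acting geometrically on any thick irreducible affine building of dimension at least two.

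The proof uses only one feature of manifolds, which makes sense for every \textit{Hadamard space}, that is, every non-empty complete CAT(0) space. All graphs below are finite and connected, with at least one edge and no loops; multiple edges are allowed. For a graph $L$ with vertex set $L(0)$ and edge set $L(1)$, let $\nu(v)=\deg(v)/(2|L(1)|)$. For $\varphi:L(0)\to X$ we set
$$E(\varphi)=\frac{1}{2|L(1)|}\sum_{\{u,v\}\in L(1)}d(\varphi(u),\varphi(v))^2,$$
$$\Var(\varphi)=\min_{z\in X}\sum_{v\in L(0)}\nu(v)\,d(\varphi(v),z)^2.$$
Let $\lambda(L)$ be the smallest non-zero eigenvalue of the normalized Laplacian of $L$. The inequality $E(\varphi)\geq\lambda(L)\Var(\varphi)$ holds when $X=\R$, hence when $X$ is a Hilbert space.

\begin{dfn} \label{kappa}
For a Hadamard space $X$, let $\kappa(X)$ be the largest $\kappa\in[0,1]$ such that $E(\varphi)\geq\kappa\,\lambda(L)\Var(\varphi)$ for every graph $L$ and every $\varphi:L(0)\to X$.

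An isometric action of a locally compact group is \textit{locally bounded} if $Kx$ is bounded for every compact subset $K$ and every point $x$. The group has \textit{Property \Fk} if all its locally bounded isometric actions on Hadamard spaces $X$ with $\kappa(X)\geq\kappa$ have a fixed point.
\end{dfn}

\begin{rmk}
Continuous actions, and all actions of discrete groups, are locally bounded. The number $\kappa(X)$ compares the nonlinear eigenvalue of Wang \cite{wang2} with the linear one. By \cite{in} it is at least $1-\delta(X)$, where $\delta$ is the Izeki-Nayatani invariant. It equals $1$ for Hadamard manifolds; we recall the short argument in the Appendix.
\end{rmk}

Let a unimodular locally compact group $\Gamma$ act on a set $\Sigma$ with compact open stabilizers $\Gamma_c$. We say that the action has \textit{finite covolume} if $\sum_{c\in\Gamma\backslash\Sigma}\vol(\Gamma_c)^{-1}<\infty$, where $\vol$ is a Haar measure. Theorem \ref{Main} comes from a statement that needs no algebraic group:

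\begin{thm} \label{main}
Let $\Sigma$ be the set of chambers of a finite product of thick, locally finite, irreducible affine buildings, each of dimension at least two. Let $\Gamma$ be a unimodular locally compact group acting on $\Sigma$ by type-preserving automorphisms, with compact open stabilizers and finite covolume. Then $\Gamma$ has Property \Fk{} for every $\kappa\in(\kappa_0,1]$, where
$$\kappa_0=\frac{9+3\sqrt2}{14}=0.9459\ldots$$
\end{thm}

\begin{prp} \label{reduction}
Theorem \ref{main} implies that the groups $G$ of Theorem \ref{Main} and all their lattices have Property \Fk{} for $\kappa>\kappa_0$. In particular, it implies Theorem \ref{Main}.
\end{prp}

\begin{proof}
The group $G$ is unimodular, and it acts continuously and properly on the product of the Bruhat-Tits buildings of its factors. These are thick, locally finite and irreducible, and their dimensions are the ranks of the factors. The type-preserving subgroup $G'$ is open, has finite index and is transitive on chambers (see \cite{tits}, Section 2). So Theorem \ref{main} applies to $G'$.

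If $\Gamma<G$ is a lattice, then $\Gamma'=\Gamma\cap G'$ is a lattice in $G'$. Let $B<G'$ be the stabilizer of a chamber. Decomposing $G'$ into double cosets $\Gamma'gB$ gives
$$\sum_{c\in\Gamma'\backslash\Sigma}\frac{1}{|\Gamma'_c|}=\frac{\vol(\Gamma'\backslash G')}{\vol(B)}<\infty,$$
so Theorem \ref{main} applies to $\Gamma'$ too. Finally, if a subgroup of finite index fixes a point of a Hadamard space, then the whole group has a finite orbit and fixes its circumcenter.
\end{proof}

A fixed point property is usually transferred to a non-cocompact lattice by induction, which requires the induction cocycle to be square-integrable. For algebraic groups this rests on the theorem of Lubotzky, Mozes and Raghunathan (see \cite{lmr,shalom}). We change the target instead, in such a way that any given distances become square-integrable. The same device gives the next two theorems, which apply in particular to the groups of Theorem \ref{Main} and to Hadamard manifolds.

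\begin{thm} \label{cocycle}
Let $G$ be a second countable locally compact group with Property \Fk, with a measure-preserving Borel action on a standard probability space $(\Omega,\mu)$. Let $X$ be a separable Hadamard space with $\kappa(X)\geq\kappa$, and let $\alpha:G\times\Omega\to\mathrm{Isom}(X)$ be any Borel cocycle. Then there is a measurable $f:\Omega\to X$ such that, for every $g\in G$, we have $f(g\omega)=\alpha(g,\omega)f(\omega)$ almost everywhere.
\end{thm}

\begin{thm} \label{ME}
\begin{enumerate}[label=(\alph*)]
\item Property \Fk{} is invariant under measure equivalence of countable groups.
\item Let $G,H$ be second countable locally compact groups, where $G$ has Property \Fk. Let $\Lambda<G\times H$ be any lattice with dense projection to $H$, acting by isometries on a Hadamard space $X$ with $\kappa(X)\geq\kappa$. Then there is a non-empty closed convex $\Lambda$-invariant subset of $X$ on which $\Lambda$ acts through a continuous isometric action of $H$.
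\end{enumerate}
\end{thm}

For algebraic $G$ and finite-dimensional symmetric $X$, Theorem \ref{cocycle} belongs to Zimmer's cocycle superrigidity \cite{zimmer}. Theorem \ref{ME}(a) is the counterpart of Furman's theorem on Property (T) \cite{furman}. Theorem \ref{ME}(b) should be compared with \cite{monod,gkm}, where $G$ and the CAT(0) space are arbitrary, but the action satisfies a condition at infinity and non-cocompact lattices satisfy an integrability condition. It shows for instance that, for $n\geq 3$, every isometric action of $\mathrm{SL}_n(\mathbb{Z}[1/p])$ on a Hadamard manifold extends continuously to $\mathrm{SL}_n(\R)$ on some non-empty closed convex invariant subset.

The paper is organized as follows. In Section \ref{sec2} we prove that convex sets which meet pairwise at large enough angles have a common point. In Section \ref{sec3} we construct the modified target. These two tools give Theorem \ref{main} in Section \ref{sec4}, with no use of the boundary at infinity. Theorems \ref{cocycle} and \ref{ME} are proved in Section \ref{sec5}.

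\begin{rmk}
We do not claim that the constant $\kappa_0$ is optimal. For arbitrary Hadamard spaces, the natural question is whether actions without a fixed point always come from the building, in the sense of geometric superrigidity (see \cite{pansu}). We do not answer it here.
\end{rmk}

\section{Finding a common point of convex sets} \label{sec2}

\begin{dfn} \label{meet}
Let $C,C'$ be non-empty closed convex subsets of a Hadamard space, and let $\theta\in(0,\pi/2]$. We say that $C$ and $C'$ \textit{meet at angle at least $\theta$} if for all $a\in C$ and $b\in C'$ there is $z\in C\cap C'$ with
$$(1-\cos\theta)\left(d(a,z)^2+d(b,z)^2\right)\leq d(a,b)^2.$$
The \textit{cosine matrix} of a family of angles $\theta_{ij}=\theta_{ji}\in(0,\pi/2]$, $1\leq i\neq j\leq n$, is the matrix $A$ with $A_{ii}=1$ and $A_{ij}=-\cos\theta_{ij}$.
\end{dfn}

The goal of this section is:

\begin{thm} \label{helly}
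Let $C_1,\ldots,C_n$ be non-empty closed convex subsets of a Hadamard space $Y$. Suppose that $C_i$ and $C_j$ meet at angle at least $\theta_{ij}$ for all $i\neq j$, and that the cosine matrix of $(\theta_{ij})$ is positive definite. Then $C_1\cap\cdots\cap C_n\neq\emptyset$.
\end{thm}

This is a nonlinear form of Kassabov's theorem on arrangements of subspaces of a Hilbert space \cite{kassabov}, which refines the method of Dymara and Januszkiewicz \cite{dj}. A related argument with three fixed point sets in a manifold appears in \cite{lavy}. Here $Y$ is an arbitrary Hadamard space.

\subsection{Standard facts on Hadamard spaces}

We write $\angle_y(a,b)$ for the Alexandrov angle at $y$ between $[y,a]$ and $[y,b]$. We will use the following facts.

\begin{enumerate}[label=(H\arabic*)]
\item Every non-empty bounded set has a unique circumcenter. Hence a group of isometries with a bounded orbit has a fixed point (\cite{bh}, II.2.7, II.2.8).
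\item A non-empty closed convex set $C$ has a nearest point projection $\pi$. If $y\notin C$ and $z\in C\setminus\{\pi(y)\}$, then $\angle_{\pi(y)}(y,z)\geq\pi/2$ (\cite{bh}, II.2.4).
\item Angles at a point satisfy the triangle inequality, and the angles of a triangle add up to at most $\pi$. If $a_s\in[y,a]$ and $b_s\in[y,b]$ are at distance $s$ from $y$, then as $s\to0$
$$d(a_s,b_s)^2=2s^2\left(1-\cos\angle_y(a,b)\right)+o(s^2),$$
$$d(a_s,b)=d(y,b)-s\cos\angle_y(a,b)+o(s)$$
(\cite{bh}, I.1.14, II.1.7, II.3.1, II.3.6).
\item On a non-empty closed convex set, a non-negative continuous convex function with bounded sublevel sets attains its minimum. This holds because nested non-empty bounded closed convex sets have a common point (\cite{monod}, Theorem 14).
\item Given finitely many points $x_v$ and weights $\nu(v)>0$ with sum $1$, the function $x\mapsto\sum_v\nu(v)d(x_v,x)^2$ has a unique minimizer $z$, the \textit{barycenter}. It depends continuously on the $x_v$, and for every $x$
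$$\sum_v\nu(v)d(x_v,x)^2\geq\sum_v\nu(v)d(x_v,z)^2+d(z,x)^2$$
(\cite{sturm}, Sections 4 and 6).
\item The $\ell^2$-product of countably many pointed Hadamard spaces is a Hadamard space. So is the space $L^2(\Omega,X)$ of square-integrable maps from a probability space to a separable Hadamard space. In both cases geodesics are computed pointwise (\cite{sturm}, Section 3).
\end{enumerate}

\subsection{The angle between two projections}

\begin{lem} \label{angle}
Suppose that $C$ and $C'$ meet at angle at least $\theta$. Let $y\notin C\cup C'$, and let $a,b$ be the projections of $y$ to $C,C'$. Then $\angle_y(a,b)\leq\pi-\theta$.
\end{lem}

\begin{proof}
We may assume $a\neq b$. If $a\in C'$, the triangle $y,a,b$ has angle at least $\pi/2$ at $b$ by (H2), so $\angle_y(a,b)\leq\pi/2\leq\pi-\theta$. The case $b\in C$ is symmetric. We therefore assume that neither $a$ nor $b$ lies in $C\cap C'$.

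By (H4), the function $d(a,\cdot)+d(b,\cdot)$ attains its minimum on $C\cap C'$ at some point $p$. For small $s>0$, let $a_s\in[p,a]\subseteq C$ and $b_s\in[p,b]\subseteq C'$ be at distance $s$ from $p$. For every $z\in C\cap C'$ we have
$$d(a_s,z)+d(b_s,z)\geq d(a,z)-\left(d(a,p)-s\right)+d(b,z)-\left(d(b,p)-s\right)\geq 2s,$$
and so $d(a_s,z)^2+d(b_s,z)^2\geq2s^2$. Definition \ref{meet}, applied to $a_s$ and $b_s$, gives $d(a_s,b_s)^2\geq2s^2(1-\cos\theta)$. By (H3), this means that $\angle_p(a,b)\geq\theta$.

The triangles $y,a,p$ and $y,b,p$ have angle at least $\pi/2$ at $a$ and at $b$ respectively, by (H2). Hence
$$\angle_y(a,b)+\angle_p(a,b)\leq\left(\angle_y(a,p)+\angle_p(a,y)\right)+\left(\angle_y(p,b)+\angle_p(y,b)\right)\leq\frac\pi2+\frac\pi2,$$
which proves the lemma.
\end{proof}

\subsection{The descent}

\begin{proof}[Proof of Theorem \ref{helly}]
Let $A$ be the cosine matrix and let $\beta>0$ be its smallest eigenvalue. Consider the continuous function
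$$\Psi(y)=\Big(\sum_{i=1}^n d(y,C_i)^2\Big)^{1/2}.$$
Since $Y$ is complete and $\Psi\geq0$, Ekeland's variational principle \cite{ekeland} provides $y\in Y$ such that
\begin{equation} \label{ek}
\Psi(y')\geq\Psi(y)-\frac{\beta}{2\sqrt n}\,d(y,y')\quad\text{for all }y'\in Y.
\end{equation}
We claim that $\Psi(y)=0$, which proves the theorem.

Suppose otherwise. Let $r_i=d(y,C_i)$, let $r=(r_1,\ldots,r_n)$, and let $a_i$ be the projection of $y$ to $C_i$. We have $\sum_jr_j(Ar)_j\geq\beta\Psi(y)^2$ and $\sum_jr_j\leq\sqrt n\,\Psi(y)$. So there is an index $j$ with $r_j>0$ and $(Ar)_j\geq\beta\Psi(y)/\sqrt n$. Let $y_t\in[y,a_j]$ be at distance $t$ from $y$. We check that, for every $i$,
\begin{equation} \label{var}
d(y_t,C_i)^2\leq r_i^2-2tA_{ji}r_i+o(t)\quad\text{as }t\to0.
\end{equation}
If $r_i=0$, the left-hand side is at most $t^2$. If $i=j$, it is at most $(r_j-t)^2$. In the remaining case, Lemma \ref{angle} gives $\cos\angle_y(a_j,a_i)\geq A_{ji}$, and by (H3)
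$$d(y_t,C_i)\leq d(y_t,a_i)\leq r_i-tA_{ji}+o(t).$$
This proves \eqref{var}. Summing over $i$, we get $\Psi(y_t)^2\leq\Psi(y)^2-2t(Ar)_j+o(t)$, and therefore
$$\Psi(y_t)\leq\Psi(y)-\frac{\beta}{\sqrt n}\,t+o(t).$$
For small $t>0$ this contradicts \eqref{ek}.
\end{proof}

\section{Making distances square-integrable} \label{sec3}

This section provides the tool that replaces cocompactness:

\begin{thm} \label{warp}
Let $X$ be a Hadamard space, and let $D:Z\to[0,\infty)$ be a measurable function on a finite measure space $(Z,m)$. There are a metric $\widehat d$ on $\widehat X=\R\times X$ and a non-decreasing function $\rho:[0,\infty)\to[0,\infty)$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\widehat X$ is a Hadamard space with the product topology, and $\kappa(\widehat X)\geq\kappa(X)$;
\item for every isometry $g$ of $X$, the map $(t,x)\mapsto(t,gx)$ is an isometry of $\widehat X$;
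\item $\widehat d((0,x),(0,y))\leq\rho(d(x,y))$ for all $x,y\in X$;
\item $\int_Z\rho(D)^2\,dm<\infty$.
\end{enumerate}
\end{thm}

The projection $\widehat X\to X$ is equivariant, so a fixed point in $\widehat X$ gives one in $X$.

\subsection{Warped products and the constant $\kappa$}

Let $w:\R\to(0,\infty)$ be convex. The \textit{warped product} $\widehat X=\R\times_wX$ is the set $\R\times X$ with the length metric $\widehat d$ obtained by giving a Lipschitz path $(t(u),x(u))$ the length
$$\int\sqrt{t'(u)^2+w(t(u))^2|x'|(u)^2}\,du,$$
where $|x'|$ is the metric speed. Alexander and Bishop \cite{ab} proved that a warped product of two Hadamard spaces with a positive convex warping function is a Hadamard space. Property (b) is clear from the definition.

\begin{lem} \label{kappawarp}
The space $\widehat X=\R\times_wX$ has the product topology, and $\kappa(\widehat X)\geq\kappa(X)$.
\end{lem}

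\begin{proof}
We first compare $\widehat X$ with a product near a point $p=(t_0,x_0)$. Let $d_0$ be the product metric of $\R$ and $(X,w(t_0)d)$, and write $E_0,\Var_0$ for the quantities $E,\Var$ computed with $d_0$. Both quantities are additive over the factors of a product and are multiplied by the same number under rescaling. Hence $\kappa(\R\times X,d_0)\geq\kappa(X)$.

Given $\varepsilon>0$, choose $r>0$ such that $(1+\varepsilon)^{-1}\leq w(t)/w(t_0)\leq1+\varepsilon$ on $I=[t_0-3r,t_0+3r]$. The two lengths of a path in $I\times X$ then agree up to a factor $1+\varepsilon$. The set $I\times X$ is convex for $d_0$. Two points of the $\widehat d$-ball $B$ of radius $r$ around $p$ are at distance at most $2r$, and a path of length less than $3r$ between them cannot leave $I\times X$. Therefore
\begin{equation} \label{bilip}
\widehat d\leq(1+\varepsilon)d_0\ \text{ on }I\times X,\qquad d_0\leq(1+\varepsilon)\widehat d\ \text{ on }B.
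\end{equation}
This proves the claim on the topology. If $\psi:L(0)\to B$, the $d_0$-barycenter of $\psi$ lies in $I\times X$, so \eqref{bilip} gives $\Var(\psi)\leq(1+\varepsilon)^2\Var_0(\psi)$ and $E_0(\psi)\leq(1+\varepsilon)^2E(\psi)$. Thus
\begin{equation} \label{local}
\kappa(X)\lambda(L)\Var(\psi)\leq(1+\varepsilon)^4E(\psi).
\end{equation}

Now let $\varphi:L(0)\to\widehat X$ be arbitrary, and take for $p$ its barycenter. Let $r_v=\widehat d(p,\varphi(v))$. For $0<s<1$, let $\varphi_s(v)\in[p,\varphi(v)]$ be at distance $sr_v$ from $p$. By convexity of the metric, $E(\varphi_s)\leq s^2E(\varphi)$. On the other hand, for every $z\in\widehat X$,
$$\widehat d(\varphi(v),z)^2\leq\left(\widehat d(\varphi_s(v),z)+(1-s)r_v\right)^2\leq\frac1s\,\widehat d(\varphi_s(v),z)^2+(1-s)r_v^2.$$
We average over $v$, with $z$ the barycenter of $\varphi_s$, and find $\Var(\varphi)\leq s^{-1}\Var(\varphi_s)+(1-s)\Var(\varphi)$. In other words, $\Var(\varphi_s)\geq s^2\Var(\varphi)$.

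For $s$ small, $\varphi_s$ takes values in $B$. Applying \eqref{local} to $\varphi_s$ and dividing by $s^2$, we get $\kappa(X)\lambda(L)\Var(\varphi)\leq(1+\varepsilon)^4E(\varphi)$. It remains to let $\varepsilon\to0$.
\end{proof}

\subsection{The choice of the warping function}

The point is that a positive convex function can decay as fast as we like.

\begin{proof}[Proof of Theorem \ref{warp}]
Choose $1\leq M_1\leq M_2\leq\cdots$ tending to infinity, such that $m(\{D>M_k\})\leq2^{-k}$ for every $k$. Define
$$w(t)=\sum_{k\geq1}\frac{\max(k-t,0)}{2^k\,k\,M_k}.$$
This function is finite, positive and convex on $\R$, and $w(k)\leq1/M_k$ for every integer $k\geq1$. We have seen that $\widehat X=\R\times_wX$ satisfies (a) and (b).

If $d(x,y)\leq M_k$, the path from $(0,x)$ to $(0,y)$ through $(k,x)$ and $(k,y)$ has length $2k+w(k)d(x,y)\leq2k+1$. So (c) holds with $\rho(r)=2N(r)+1$, where $N(r)=\min\{k\geq1:r\leq M_k\}$. Finally, $m(\{N(D)>k\})\leq2^{-k}$ for all $k\geq1$, which gives (d).
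\end{proof}

\section{Fixing a point in $X$} \label{sec4}

A \textit{chamber system} of rank $n\geq2$ is a non-empty set $\Sigma$ with $n$ equivalence relations. The classes of the $i$-th relation are the \textit{$i$-panels}. For $i\neq j$, the classes of the equivalence relation generated by the $i$-th and the $j$-th are the \textit{$\{i,j\}$-residues}. The system is \textit{connected} if the $n$ relations together generate a relation with a single class. Automorphisms are required to preserve each relation. A finite $\{i,j\}$-residue $R$ defines a connected bipartite graph $L_R$: the vertices are the $i$-panels and the $j$-panels in $R$, and each chamber of $R$ is an edge joining its two panels.

We will deduce Theorem \ref{main} from the following criterion:

\begin{thm} \label{criterion}
Let $\Sigma$ be a connected chamber system in which all $\{i,j\}$-residues are finite, and let $\kappa\in(0,1]$. Let $(\theta_{ij})$ be angles with positive definite cosine matrix, such that for every $\{i,j\}$-residue $R$ one of the following holds:
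\begin{itemize}
\item $\kappa\,\lambda(L_R)\geq1-\cos\theta_{ij}$;
\item $L_R$ is a complete bipartite graph.
\end{itemize}
Let $\Gamma$ be a unimodular locally compact group acting on $\Sigma$ by automorphisms, with compact open stabilizers and finite covolume. Then $\Gamma$ has Property \Fk.
\end{thm}

\subsection{The space of equivariant functions}

The convex sets in the next proof are modelled on the subspaces used for unitary representations in \cite{gro,oppenheim}.

\begin{proof}[Proof of Theorem \ref{criterion}]
Note that $\Sigma$ is countable. For a $\Gamma$-invariant function $h:\Sigma\to[0,\infty)$ we write
$$\int h=\sum_{c\in\Gamma\backslash\Sigma}\frac{h(c)}{\vol(\Gamma_c)}.$$
By unimodularity, this does not depend on the choice of representatives. It is the integral for a finite measure on $\Gamma\backslash\Sigma$.

Let $\Sigma_{ij}$ be the set of $\{i,j\}$-residues, and let $R\in\Sigma_{ij}$. An element of $\Gamma$ that sends one chamber of $R$ into $R$ belongs to the stabilizer $\Gamma_R$. In particular, for $c\in R$ the group $\Gamma_c$ is a subgroup of $\Gamma_R$ whose index is the cardinality of the orbit $\Gamma_Rc$. Grouping the chambers by residues, we obtain
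\begin{equation} \label{unfold}
\int h=\sum_{R\in\Gamma\backslash\Sigma_{ij}}\frac{1}{\vol(\Gamma_R)}\sum_{c\in R}h(c).
\end{equation}

Consider a locally bounded isometric action of $\Gamma$ on a Hadamard space $X$ with $\kappa(X)\geq\kappa$. Each $\Gamma_c$ has a fixed point by (H1), so there is a $\Gamma$-equivariant function $f_0:\Sigma\to X$. Let $D(c)$ be the maximum of $d(f_0(c),f_0(c'))$ over the finitely many chambers $c'$ that share a panel with $c$. We apply Theorem \ref{warp} to the function $D$ on $\Gamma\backslash\Sigma$, and we replace $X$ by $\widehat X$ and $f_0$ by $(0,f_0)$. Since a fixed point in $\widehat X$ gives one in $X$, we may assume from now on that $\int D^2<\infty$.

Let $Y$ be the set of equivariant functions $f:\Sigma\to X$ with $\int d(f,f_0)^2<\infty$, with the metric $d_Y(f,f')=(\int d(f,f')^2)^{1/2}$. Evaluation at representatives of the orbits identifies $Y$ with the $\ell^2$-product of the fixed point sets $X^{\Gamma_c}$, rescaled by $\vol(\Gamma_c)^{-1/2}$ and pointed at $f_0(c)$. So $Y$ is a Hadamard space by (H6). The sets
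$$C_i=\{f\in Y:\ f\text{ is constant on every }i\text{-panel}\}$$
are closed and convex. To see that $C_i$ is non-empty, let $f_i(c)$ be the circumcenter of the image under $f_0$ of the $i$-panel of $c$. This image has circumradius at most $D(c)$, so $d(f_i(c),f_0(c))\leq D(c)$ and $f_i\in C_i$.

We now show that $C_i$ and $C_j$ meet at angle at least $\theta_{ij}$. First, for every $R\in\Sigma_{ij}$ and every $\varphi:L_R(0)\to X$ we have
\begin{equation} \label{poincare}
(1-\cos\theta_{ij})\Var(\varphi)\leq E(\varphi).
\end{equation}
In the first case of the hypothesis, this follows from Definition \ref{kappa}. In the second case, let $U,W$ be the two sides of $L_R$, and let $x$ be the barycenter of $(\varphi(u))_{u\in U}$ with equal weights. Applying (H5) at each $\varphi(v)$, $v\in W$, and averaging, we get
$$2E(\varphi)\geq\frac1{|U|}\sum_{u\in U}d(\varphi(u),x)^2+\frac1{|W|}\sum_{v\in W}d(\varphi(v),x)^2\geq2\Var(\varphi),$$
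which implies \eqref{poincare}.

Let $a\in C_i$ and $b\in C_j$. For $R\in\Sigma_{ij}$, define $\varphi_R:L_R(0)\to X$ using the values of $a$ on the $i$-panels and those of $b$ on the $j$-panels. For $c\in R$, let $z(c)$ be the barycenter of $\varphi_R$ with weights $\nu$. The function $z:\Sigma\to X$ is equivariant by uniqueness of barycenters, and it is constant on $i$-panels and on $j$-panels. Multiplied by $2|R|$, inequality \eqref{poincare} for $\varphi_R$ reads
$$(1-\cos\theta_{ij})\sum_{c\in R}\left(d(a(c),z(c))^2+d(b(c),z(c))^2\right)\leq\sum_{c\in R}d(a(c),b(c))^2.$$
By \eqref{unfold}, it follows that
$$(1-\cos\theta_{ij})\left(\int d(a,z)^2+\int d(b,z)^2\right)\leq d_Y(a,b)^2.$$
In particular $z\in Y$. Hence $z\in C_i\cap C_j$, and this is the inequality of Definition \ref{meet}.

By Theorem \ref{helly}, some $f\in Y$ is constant on all panels. As $\Sigma$ is connected, $f$ is constant, and by equivariance its value is fixed by $\Gamma$.
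\end{proof}

\subsection{The eigenvalues of generalized polygons}

The chambers of a building with Coxeter matrix $(m_{ij})$ form a connected chamber system. Suppose that the building is thick, that its panels are finite, and that $m=m_{ij}<\infty$. Then for each $\{i,j\}$-residue $R$, the graph $L_R$ is the incidence graph of a finite thick generalized $m$-gon. If $m=2$, it is complete bipartite. If $m\geq3$, the vertices on its two sides have constant degrees $s+1$ and $t+1$, with $s,t\geq2$, and $s=t$ if $m=3$. By the computation of Feit and Higman \cite{feithigman} (see also \cite{garland}, Proposition 7.10), the second largest eigenvalue of the adjacency matrix is $(s+t+2\sqrt{st}\cos(2\pi/m))^{1/2}$. Therefore
\begin{equation} \label{fh}
\lambda(L_R)=1-\sqrt{\frac{s+t+2\sqrt{st}\cos(2\pi/m)}{(s+1)(t+1)}}.
\end{equation}

\begin{lem} \label{eigen}
Let $\lambda_3=1-\sqrt2/3$, $\lambda_4=1/3$ and $\lambda_6=1-\sqrt{2/3}$. For $m\in\{3,4,6\}$ we have $\lambda(L_R)\geq\lambda_m$, and $\kappa\lambda_m>1-\cos(\pi/m)$ whenever $\kappa>\kappa_0$.
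\end{lem}

\begin{proof}
For $m=3$, the fraction in \eqref{fh} is $s/(s+1)^2\leq2/9$. For $m=4$, it is $(s+t)/((s+1)(t+1))$, and this is at most $4/9$ because
$$4(s+1)(t+1)-9(s+t)=4(s-2)(t-2)+3(s-2)+3(t-2)\geq0.$$
For $m=6$, we have $s+t+\sqrt{st}\leq\frac32(s+t)$, so the fraction is at most $2/3$. The second claim follows from
$$\kappa_0\lambda_3=\frac12,\qquad\kappa_0\lambda_4>0.31>1-\frac{\sqrt2}{2},\qquad\kappa_0\lambda_6>0.17>1-\frac{\sqrt3}{2}.$$
\end{proof}

\subsection{Conclusion}

It remains to compare the cosine matrix with that of the affine Weyl group. The idea of this comparison is taken from \cite{gro}, Lemma 4.5.

\begin{proof}[Proof of Theorem \ref{main}]
Since no factor of the building is a tree, we have $m_{ij}\in\{2,3,4,6\}$ for all $i\neq j$. Since every factor is affine, the cosine matrix $B$ of the angles $\pi/m_{ij}$ is positive semidefinite (\cite{humphreys}, Sections 2.5 and 4.7).

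Let $\kappa\in(\kappa_0,1]$. Set $\theta_{ij}=\pi/2$ if $m_{ij}=2$, and define $\theta_{ij}\in(0,\pi/2)$ by $\cos\theta_{ij}=1-\kappa\lambda_{m_{ij}}$ otherwise. By Lemma \ref{eigen}, every residue satisfies the condition of Theorem \ref{criterion}, and there is $\tau\in(0,1)$ such that $\cos\theta_{ij}\leq\tau\cos(\pi/m_{ij})$ for all $i\neq j$. Let $A$ be the cosine matrix of $(\theta_{ij})$. For $x\in\R^n$, write $x^+=(|x_1|,\ldots,|x_n|)$. Then
$$\langle Ax,x\rangle\geq\langle Ax^+,x^+\rangle\geq(1-\tau)\|x\|^2+\tau\langle Bx^+,x^+\rangle\geq(1-\tau)\|x\|^2.$$
So $A$ is positive definite, and Theorem \ref{criterion} applies.
\end{proof}

By Proposition \ref{reduction}, Theorem \ref{Main} is proved as well.

\begin{rmk}
Theorem \ref{criterion} also applies outside the affine case. Consider a thick building of rank $n\geq2$ with all $m_{ij}$ finite, whose panels are finite and have at least $q+1$ chambers. By \eqref{fh}, we have $1-\lambda(L_R)\leq2/\sqrt{q+1}$. If $q+1>4(n-1)^2$, the corresponding cosine matrix is strictly diagonally dominant, so groups of finite covolume have Property $(\mathrm{F}_1)$. Some bound on the thickness is needed here: Caprace, Lou\'e and Thom \cite{clt} have recently shown that Property (T) can fail for such groups in low thickness.

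One can also take a discrete group $\Gamma$ generated by subgroups $H_1,\ldots,H_n$, any two of which generate a finite group, and let $\Sigma=\Gamma$ with the cosets $\gamma H_i$ as $i$-panels. Then $1-\lambda(L_R)$ is at most the cosine of the angle between $H_i$ and $H_j$ in the sense of \cite{kassabov}, as one sees from the regular representation of $\langle H_i,H_j\rangle$. So in this setting Kassabov's criterion for Property (T) yields a fixed point on every Hadamard manifold. For $n=3$, this removes the lower curvature bound from the criterion of \cite{lavy}.
\end{rmk}

\section{Passing to cocycles} \label{sec5}

\subsection{Invariant sections}

In Theorem \ref{cocycle}, a Borel cocycle is a map $\alpha$ such that $(g,\omega)\mapsto\alpha(g,\omega)x$ is Borel for each $x\in X$, and such that for all $g,h\in G$ we have $\alpha(gh,\omega)=\alpha(g,h\omega)\alpha(h,\omega)$ almost everywhere.

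\begin{lem} \label{L2}
If $X$ is a separable Hadamard space, then $\kappa(L^2(\Omega,X))\geq\kappa(X)$.
\end{lem}

\begin{proof}
Let $\varphi:L(0)\to L^2(\Omega,X)$, and let $\varphi_\omega(v)=\varphi(v)(\omega)$. The barycenter $z(\omega)$ of $\varphi_\omega$ is measurable in $\omega$ by (H5). It is square-integrable, because for any $x_0\in X$
$$\sum_v\nu(v)d(\varphi_\omega(v),z(\omega))^2\leq\sum_v\nu(v)d(\varphi_\omega(v),x_0)^2.$$
Hence $\Var(\varphi)\leq\int\Var(\varphi_\omega)\,d\mu$. Since $E(\varphi)=\int E(\varphi_\omega)\,d\mu$, the lemma follows by integrating the inequality of Definition \ref{kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
Fix $x_0\in X$ and a probability measure $m$ on $G$ that is equivalent to the Haar measure. We apply Theorem \ref{warp} to the function $D(g,\omega)=d(\alpha(g,\omega)x_0,x_0)$ on $(G\times\Omega,m\times\mu)$. The space $\widehat X$ is separable, and a solution with values in $\widehat X$ projects to one with values in $X$. Replacing $X$ by $\widehat X$ and $x_0$ by $(0,x_0)$, we may therefore assume that $D$ is square-integrable.

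The function $\ell(g)=(\int_\Omega D(g,\omega)^2\,d\mu)^{1/2}$ is then measurable and finite almost everywhere. The cocycle identity and the invariance of $\mu$ give $\ell(gh)\leq\ell(g)+\ell(h)$ and $\ell(g^{-1})=\ell(g)$. So $\{\ell<\infty\}$ is a conull subgroup, which must be all of $G$. For some $M$, the set $S=\{\ell\leq M\}$ has positive measure. By the Steinhaus-Weil theorem $SS^{-1}$ is a neighborhood of the identity, and $\ell\leq2M$ on it. Thus $\ell$ is bounded on compact sets.

It follows that the formula $(gf)(g\omega)=\alpha(g,\omega)f(\omega)$ defines a locally bounded isometric action of $G$ on $L^2(\Omega,X)$, since $g$ moves the constant function $x_0$ by $\ell(g)$. By Lemma \ref{L2} and Property \Fk, this action has a fixed point, which is the required $f$.
\end{proof}

\subsection{Measure equivalence and lattices in products}

Once Theorem \ref{cocycle} is available, Theorem \ref{ME} follows by known arguments (compare \cite{furman,shalom,monod}). We give the details.

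\begin{lem} \label{coupling}
Let $G$ be a second countable locally compact group with Property \Fk, and let $\Lambda$ be a countable group. Suppose that they have commuting measure-preserving Borel actions on a standard measure space $Z$, and that $\Lambda$ has a Borel fundamental domain $\Omega$ of finite positive measure. Let $\Lambda$ act by isometries on a separable Hadamard space $X$ with $\kappa(X)\geq\kappa$. Then there is a measurable $\Lambda$-equivariant map $\Phi:Z\to X$ such that, for every $g\in G$, we have $\Phi\circ g=\Phi$ almost everywhere.
\end{lem}

\begin{proof}
For $g\in G$ and $\omega\in\Omega$, let $\alpha(g,\omega)$ be the element of $\Lambda$ such that $g\cdot\omega:=\alpha(g,\omega)g\omega$ lies in $\Omega$. This defines a measure-preserving action of $G$ on $\Omega$ and a Borel cocycle over it. Let $f$ be given by Theorem \ref{cocycle}, and set $\Phi(\gamma\omega)=\gamma f(\omega)$ for $\gamma\in\Lambda$ and $\omega\in\Omega$. Then $\Phi(g\omega)=\alpha(g,\omega)^{-1}f(g\cdot\omega)=\Phi(\omega)$ for almost every $\omega\in\Omega$, and the lemma follows by equivariance.
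\end{proof}

\begin{proof}[Proof of Theorem \ref{ME}]
In both parts we are given an action of a countable group $\Lambda$ on a Hadamard space $X$ with $\kappa(X)\geq\kappa$. Passing to a closed convex subset does not decrease $\kappa$, since the subset contains the barycenters of its points. Replacing $X$ by the closed convex hull of an orbit, we may assume that $X$ is separable.

(a) Suppose that $\Lambda$ is measure equivalent to a countable group $\Gamma$ with Property \Fk. By definition, the two groups have commuting measure-preserving actions on a standard measure space $Z$, each with a fundamental domain of finite positive measure. The map $\Phi$ of Lemma \ref{coupling} descends to $\Gamma\backslash Z$, which carries a finite $\Lambda$-invariant measure. So $\Lambda$ preserves a probability measure on $X$. A ball of measure larger than $1/2$ meets all its translates. Hence the orbits are bounded, and (H1) gives a fixed point.

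(b) Let $p:\Lambda\to H$ be the projection. The group $G\times H$ is unimodular, since it has a lattice. We apply Lemma \ref{coupling} to $Z=G\times H$, with $\Lambda$ acting on the left and $G$ on the right. By Fubini's theorem, $\Phi$ agrees almost everywhere with a function of the second variable. This gives a measurable $f:H\to X$ such that $f(p(\gamma)h)=\gamma f(h)$ for all $\gamma\in\Lambda$ and almost every $h$.

For $k\in H$, the function $h\mapsto d(f(h),f(hk))$ is essentially invariant under left translation by the dense subgroup $p(\Lambda)$. So it is almost everywhere equal to a constant $\eta(k)$. We have $\eta(kk')\leq\eta(k)+\eta(k')$ and $\eta(k^{-1})=\eta(k)$. Given $\varepsilon>0$, separability provides a set $S\subseteq H$ of finite positive measure whose image under $f$ has diameter at most $\varepsilon$. For $k$ near the identity, $S\cap Sk^{-1}$ has positive measure, and so $\eta(k)\leq\varepsilon$. It follows that $\eta$ is continuous.

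By Fubini's theorem, there is a conull set $H_0\subseteq H$ such that, for each $h\in H_0$, we have $d(f(h),f(h'))=\eta(h^{-1}h')$ for almost every $h'$. For $h_1,h_2\in H_0$ we get
$$d(f(h_1),f(h_2))\leq\eta(h_1^{-1}h')+\eta(h_2^{-1}h')$$
for almost every $h'$, and hence by continuity for $h'=h_2$. Choose $h$ such that $p(\gamma)h\in H_0$ and $f(p(\gamma)h)=\gamma f(h)$ for all $\gamma\in\Lambda$. Then $d(f(h),\gamma f(h))\leq\eta(h^{-1}p(\gamma)h)$ for all $\gamma$, so $f(h)$ belongs to
$$X_1=\{x\in X:\ \gamma_nx\to x\text{ whenever }\gamma_n\in\Lambda\text{ and }p(\gamma_n)\to e\}.$$
The set $X_1$ is closed and $\Lambda$-invariant, and it is convex because displacement functions are convex. If $x\in X_1$ and $p(\gamma_n)\to k\in H$, then $(\gamma_nx)$ is a Cauchy sequence whose limit depends only on $k$ and $x$. Calling this limit $kx$ defines a continuous isometric action of $H$ on $X_1$ such that $p(\gamma)x=\gamma x$ for all $\gamma\in\Lambda$.
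\end{proof}

\appendix
\section{Appendix}

For completeness we prove the following fact, which is known from \cite{wang,in}.

\begin{prp}
A Hadamard manifold $X$ of any dimension is a Hadamard space with $\kappa(X)=1$.
\end{prp}

\begin{proof}
By the Cartan-Hadamard theorem for Hilbert manifolds (\cite{lang}, Chapters IX and XI), $X$ is CAT(0), and each exponential map $\exp_z:T_zX\to X$ is a diffeomorphism with $1$-Lipschitz inverse.

Let $\varphi:L(0)\to X$ have barycenter $z$, and let $\psi=\exp_z^{-1}\circ\,\varphi$. The gradient of $d(\varphi(v),\cdot)^2$ at $z$ is $-2\psi(v)$, so the minimality of $z$ gives $\sum_v\nu(v)\psi(v)=0$. As $\|\psi(v)\|=d(z,\varphi(v))$, it follows that $\Var(\psi)=\Var(\varphi)$. Since $T_zX$ is a Hilbert space, we conclude that
$$E(\varphi)\geq E(\psi)\geq\lambda(L)\Var(\psi)=\lambda(L)\Var(\varphi).$$
\end{proof}

\end{document}
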